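# Multicolour triangle Ramsey numbers are at least $k^{k/2-o(k)}$, and the Erdős–Graham problem for the seven-cycle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $R_k(K_3)\ge (c\sqrt k/\log^{3/2}k)^k$. The best previous lower bound was $(ck^{1/3}/\log k)^k$. It follows that $R_k(C_7)/R_k(K_3)\to0$, which settles the seven-cycle case of a problem of Erdős and Graham. The construction combines an iterated extended product, resembling the cap set constructions of Edel and Tyrrell, with a new adaptive rule for joining its pieces. We also show that the exponent $1/2$ is optimal for colourings of this type.

## 1. Introduction

Let $R_k(F)$ be the least $n$ such that every $k$-colouring of the edges of $K_n$ contains a monochromatic copy of $F$. We write $\log$ for the base-2 logarithm and $\ln^{(p)}$ for the $p$-fold iterated natural logarithm.

### Previous results

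The classical upper bound is $R_k(K_3)=O(k!)$ [6]. For a long time all known lower bounds were exponential, reaching $\Omega(3.28^k)$ in [1]. In 2026 OpenAI [10] proved

$$R_k(K_3)\ge\left(\frac{ck^{1/3}}{\log k}\right)^k. \tag{1}$$

To my knowledge this is the best bound so far. Steiner [11] extended it to longer odd cycles.

Erdős and Graham (see [5]) asked for a proof that

$$\lim_{k\to\infty}\frac{R_k(C_{2\ell+1})}{R_k(K_3)}=0\qquad\text{for every }\ell\ge2. \tag{2}$$

Axenovich, Cames van Batenburg, Janzer, Michel and Rundström [3] proved that, for all $k$ and $\ell$,

$$R_k(C_{2\ell+1})\le(4\ell-2)^k k^{k/\ell}+1. \tag{3}$$

The refinements in [9, 7] improve only the exponential factor. Together, (1) and (3) give (2) for $\ell\ge4$. They do not give it for $\ell=3$: both bounds then have exponent $1/3$, and the lower-order factors go the wrong way.

### New results

**Theorem 1.** For every $k\ge10^{19}$,

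$$R_k(K_3)>\left(\frac{\sqrt k}{700\,\log^{3/2}k}\right)^k.$$

Dividing (3) by this bound gives the following.

**Theorem 2.** For every fixed $\ell\ge3$,

$$\frac{R_k(C_{2\ell+1})}{R_k(K_3)}\le k^{-\left(\frac12-\frac1\ell-o(1)\right)k}.$$

In particular, (2) holds for the seven-cycle.

Our colourings belong to a class that we call *nested*, defined in Section 2. Within this class, Theorem 1 has the right exponent.

**Theorem 3.** A complete graph with a nested $k$-colouring has at most $(4\sqrt k)^k$ vertices.

Theorem 1 also improves two results of Steiner [11]. Put $\mathcal O_p=\{C_3,C_5,\dots,C_{2p+1}\}$, and define $R_k(\mathcal O_p)$ by forbidding all of these cycles.

**Corollary 4.**

(a) For fixed $p\ge1$, we have $R_k(\mathcal O_p)\ge(\ln^{(p-1)}k)^{k/2-o(k)}$.

(b) There is a constant $K$ such that, for all $r\ge2$, every graph of chromatic number at least $\exp(Kr^2\log^4r)$ has a triangle-free subgraph of chromatic number greater than $r$.

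The bounds in [11] have $k/3$ in place of $k/2$ in (a), and $\exp(r^{3+\varepsilon})$ in (b).

I do not prove (2) for the five-cycle, which is now the only remaining case. Nor do I close the gap between $k^{k/2}$ and $k!$ for general colourings.

### Method and credit

The extended product of Edel [4] and Tyrrell [12] is a union of products. Each product has a small factor in certain coordinates. The sets of these coordinates have constant size and form an *admissible* family. In particular, for any two products, each has a small factor in a coordinate where the other does not. These coordinates rule out forbidden configurations between products, and the number of products outweighs the loss from the small factors. Tyrrell's main step is to apply this construction to the admissible families themselves.

The recursion behind (1) has the same shape, with "small factor" replaced by "unused colour". It joins its pieces using a hat-guessing lemma that originates in [2]. With $H$ levels of recursion, that lemma needs about $H^2$ coordinates, which leads to about $H^3$ colours.

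We run the recursion on the admissible families alone, and colour the edges only at the end. The counting is essentially that of [10]. The difference is that the rule joining two pieces can now use their entire recursive structure, whereas [10] uses only a proper vertex colouring of each colour class. This allows guesses that adapt from level to level. Our main new tool, Proposition 7, uses such guesses to join two pieces with $O(H\log^2H)$ coordinates.

## 2. Admissible sets and nested colourings

Let $C$ be a finite set of colours. A *word* on $C$ is a vector $x=(x_c)_{c\in C}$ of positive integers. Its *level sets* are

$$P_j(x)=\{c\in C:x_c=j\}.$$

Two words *agree at level $j$* if their $j$th level sets are equal. For distinct words $x,y$, let $\delta(x,y)$ be the first level at which they disagree.

In a set $V$ of words, a *block of depth $j$* is an equivalence class for agreement at all of the levels $1,\dots,j$. The only block of depth $0$ is $V$.

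For $c\in C$, write

$$x\prec_c y\quad\text{if } x_c<y_c \text{ and } x,y \text{ agree at every level below } x_c.$$

In this case $\delta(x,y)=x_c$.

**Definition.** A set $V$ of words is *$s$-admissible* if, for all distinct $x,y\in V$ and $j=\delta(x,y)$, both $P_j(x)\setminus P_j(y)$ and $P_j(y)\setminus P_j(x)$ have at least $s$ elements.

This is a multilevel version, with multiplicity $s$, of the pair condition for admissible sets in [12].

**Definition.** Let $V$ be a finite set of words on $C$. A colouring of the pairs of $V$ by $C$ is *nested* if the following hold for every $c\in C$.

* **(N1)** If $xy$ has colour $c$, then $x\prec_c y$ or $y\prec_c x$.
* **(N2)** There are no $x\prec_c y\prec_c z$ such that $xy$ and $xz$ both have colour $c$.

**Lemma 5.** A nested colouring has no monochromatic triangle.

*Proof.* Suppose that $xyz$ is a triangle of colour $c$. By (N1), the values $x_c,y_c,z_c$ are distinct, say $x_c<y_c<z_c$. Then (N1) gives $x\prec_c y\prec_c z$, contradicting (N2). ∎

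Throughout Sections 2–4, $L\ge20$ is an integer and

$$H=2^L,\qquad m=8L,\qquad \lambda=2HL,\qquad s=32\lambda m=512HL^2.$$

Since $L\ge20$, we have

$$\lambda\le s\le H^2,\qquad m\le 2^{L/2}. \tag{4}$$

**Lemma 6 (iterated extended product).** Let $t\ge sL$ be an integer, let $1\le i\le H$, and let $|C|=it$. There is an $s$-admissible set $V\subseteq[i]^C$ with $|V|\ge(i!/8^i)^t$.

*Proof.* For $i=1$, take the single all-ones word. Now let $i\ge2$.

Choose a maximal family $\mathcal P$ of $t$-subsets of $C$ such that $|P\setminus Q|\ge s$ for all distinct $P,Q\in\mathcal P$. Put $u=t/s\ge L$. For a fixed $t$-set $P$, the number of $t$-sets $Q$ with $|P\setminus Q|<s$ is

$$\sum_{d<s}\binom td\binom{(i-1)t}{d}\le2^t\binom{Ht}{s}\le2^tH^s(eu)^s\le8^t.$$

Here we used $H^s=2^{sL}\le2^t$ and $eu\le2^u$. By maximality,

$$|\mathcal P|\ge\binom{it}{t}8^{-t}\ge(i/8)^t.$$

For each $P\in\mathcal P$, induction gives an $s$-admissible set of at least $((i-1)!/8^{i-1})^t$ words in $[i-1]^{C\setminus P}$. Add $1$ to all their entries and call the resulting set $V_P$. Define

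$$V=\bigcup_{P\in\mathcal P}\ \{1\}^P\times V_P.$$

Words from different terms of this union disagree at level $1$, and satisfy the admissibility condition by the choice of $\mathcal P$. Words from the same term satisfy it by induction. The union is disjoint, so it has the required size. ∎

## 3. The joining rule

We regard elements of $[H]^s$ as words on $[s]$, so that $\prec_d$ is defined for each $d\in[s]$.

**Proposition 7.** There is a map

$$\gamma:[H]^s\times[H]^s\longrightarrow\{\mathsf A,\mathsf B\}\times[s]$$

with the following properties.

* **(A)** If $\gamma(\xi,\eta)=\gamma(\xi',\eta)=(\mathsf A,d)$, then $\xi_d=\xi'_d$.
* **(B)** If $\gamma(\xi,\eta)=\gamma(\xi,\eta')=(\mathsf B,d)$, then $\eta\prec_d\eta'$ does not hold.

Requiring $\eta_d=\eta'_d$ in (B) would give the hat-guessing problem used in [10]. The weaker conclusion above is all that (N2) needs.

The proof goes as follows. Each $\eta$ is summarised by a message, and the message determines a guess for every coordinate of $\xi$. For a given $\xi$, fewer than $\lambda$ messages have all their guesses wrong. Given this short list, we read $\eta$ level by level and predict one of its coordinates.

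*Proof.*

**Step 1: an auxiliary set system.** Put $r=36L$ and $n=sm^r$. We claim that there are sets $F_{h,\alpha}\subseteq[s]$, indexed by $(h,\alpha)\in[H]\times[n]$, with the following properties.

* **(F1)** For every $h\in[H]$ and every $E\subseteq[s]$ with $|E|\ge s/m$, some $F_{h,\alpha}$ is contained in $E$.
* **(F2)** For any $u\le\lambda$ distinct indices, the union of the corresponding sets has at least $16u$ elements.

Let each $F_{h,\alpha}$ be the set of values of $r$ uniform samples from $[s]$, with all samples independent. The probability that (F1) fails is at most

$$H2^s(1-m^{-r})^n\le H(2/e)^s<\tfrac12.$$

If (F2) fails, then for some $1\le u\le\lambda$ there are $u$ of the sets lying in a common set of size $16u$. The probability of this is at most

$$\sum_{u=1}^{\lambda}(Hn)^u s^{16u}\left(\frac{16u}{s}\right)^{ru}
\le\sum_{u\ge1}\left(Hs^{17}\Big(\frac{16\lambda m}{s}\Big)^{r}\right)^{u}
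\le\sum_{u\ge1}H^{-u}<\tfrac12.$$

Here we used $Hs^{17}\le H^{35}$ and $(16\lambda m/s)^r=2^{-r}=H^{-36}$. This proves the claim. Fix such sets.

**Step 2: messages.** Assign a message $\mu(\eta)$ to each $\eta\in[H]^s$ as follows.

* Suppose that $\eta$ takes at least $m$ distinct values. Let $h_1<\dots<h_m$ be the $m$ smallest, and put $d_i=\min P_{h_i}(\eta)$. The message is the sequence
$$\mu(\eta)=\big((d_1,h_1),\dots,(d_m,h_m)\big).$$
Call it *long*. The coordinates $d_1,\dots,d_m$ are distinct.

* Otherwise, some level set $P_h(\eta)$ has size at least $s/m$. By (F1), we can choose $(h,\alpha)$ with $F_{h,\alpha}\subseteq P_h(\eta)$. The message is $\mu(\eta)=(h,\alpha)$. Call it *short*.

Let $\mathcal M$ be the set of messages that occur. By (4), there are at most $(sH)^m\le2^{24L^2}$ long messages and at most $Hsm^r\le2^{3L+18L^2}$ short messages. Hence $|\mathcal M|\le2^{25L^2}$.

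**Step 3: short lists.** This step is a version of the random matrix argument in [2, 10]. For a map $G:\mathcal M\to[H]^s$, define

$$\mathcal U(\xi)=\{\mu\in\mathcal M: G(\mu)_d\ne\xi_d\text{ for all }d\in[s]\}.$$

Choose $G$ uniformly at random. The probability that some $\xi$ has $|\mathcal U(\xi)|\ge\lambda$ is at most

$$H^s|\mathcal M|^{\lambda}(1-1/H)^{s\lambda}\le2^{sL+50HL^3}e^{-2sL}\le(2/e)^{2sL}<1.$$

Fix $G$ such that $|\mathcal U(\xi)|<\lambda$ for every $\xi$.

In Steps 4 and 5 we fix $\xi$ and write $\mathcal U=\mathcal U(\xi)$. The choices in these steps are made once for each $\xi$.

**Step 4: reserved coordinates.** Apply Hall's theorem to $16$ copies of $F_\mu$ for each short message $\mu\in\mathcal U$. By (F2), we obtain pairwise disjoint sets $E_\mu\subseteq F_\mu$, each of size $16$.

Choose $\rho(\mu)\in E_\mu$ independently and uniformly, and call the chosen coordinates *reserved*. The map $\rho$ is injective.

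Any given $4L$ distinct coordinates are all reserved with probability at most $16^{-4L}$. Thus the probability that some long message in $\mathcal U$ has at least $4L$ reserved coordinates is at most

$$\lambda\binom{8L}{4L}16^{-4L}\le H^2\cdot H^{-8}<1.$$

Fix $\rho$ so that every long message in $\mathcal U$ has fewer than $4L$ reserved coordinates.

**Step 5: predictions.** We use the halving rule from online learning (see [8]). Let $\sigma$ be a proper initial segment, possibly empty, of a long message in $\mathcal U$. Define $g(\sigma)$ to be a pair $(d,h)$ that immediately follows the initial segment $\sigma$ in the largest number of long messages of $\mathcal U$. Break ties in a fixed way.

Let $\mu=(\mu_1,\dots,\mu_m)\in\mathcal U$ be long, with $\mu_i=(d_i,h_i)$. Its *$i$th prediction* is $g(\mu_1,\dots,\mu_{i-1})$. This prediction is *correct* if it equals $\mu_i$, and *wrong* otherwise. Call $i$ *good* for $\mu$ if:

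1. the $i$th prediction is correct;
2. $d_i$ is not the coordinate of any earlier prediction for $\mu$;
3. $d_i$ is not reserved.

We claim that $\mu$ has a good index.

Let $N_i$ be the number of long messages in $\mathcal U$ beginning with $\mu_1,\dots,\mu_i$. Then

$$\lambda>N_0\ge N_1\ge\dots\ge N_m\ge1.$$

If the $i$th prediction is wrong, some other continuation is at least as frequent as $\mu_i$, so $N_i\le N_{i-1}/2$. Therefore at most $\log\lambda\le2L$ indices violate condition 1.

If $i$ violates condition 2, then the earlier prediction with coordinate $d_i$ was wrong, since $d_1,\dots,d_m$ are distinct. For the same reason, each wrong prediction accounts for at most one such $i$. So at most $2L$ indices violate condition 2.

By Step 4, fewer than $4L$ indices violate condition 3. Since $m=8L$, a good index exists. Fix one for each long $\mu\in\mathcal U$.

**Step 6: definition of $\gamma$.** Given $(\xi,\eta)$, put $\mu=\mu(\eta)$.

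* If $\mu\notin\mathcal U(\xi)$, set $\gamma(\xi,\eta)=(\mathsf A,d)$, where $d$ is the least coordinate with $G(\mu)_d=\xi_d$.
* If $\mu\in\mathcal U(\xi)$ is short, set $\gamma(\xi,\eta)=(\mathsf B,\rho(\mu))$.
* If $\mu\in\mathcal U(\xi)$ is long, set $\gamma(\xi,\eta)=(\mathsf B,d_i)$, where $i$ is its chosen good index.

Property (A) holds because both $\xi_d$ and $\xi'_d$ equal $G(\mu(\eta))_d$.

To prove (B), suppose that $\gamma(\xi,\eta)=\gamma(\xi,\eta')=(\mathsf B,d)$ and $\eta\prec_d\eta'$. Put $\mu=\mu(\eta)$ and $\mu'=\mu(\eta')$.

If $d$ is reserved, both messages are short. Since $\rho$ is injective, they are the same message $(h,\alpha)$. As $d\in F_{h,\alpha}$, we get $\eta_d=h=\eta'_d$, a contradiction.

If $d$ is not reserved, both messages are long. Let $i$ and $i'$ be their chosen good indices, so that

$$\mu_i=(d,\eta_d),\qquad \mu'_{i'}=(d,\eta'_d).$$

The words $\eta$ and $\eta'$ agree at all levels below $\eta_d$. Hence $\mu$ and $\mu'$ have the same first $i-1$ entries. Since $\eta'_d>\eta_d$, it follows that $i'\ge i$. The two messages also have the same $i$th prediction. This prediction is $(d,\eta_d)$, because $i$ is good for $\mu$.

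If $i'=i$, this contradicts condition 1 for $\mu'$. If $i'>i$, it contradicts condition 2 for $\mu'$. This proves (B). ∎

## 4. Proof of Theorem 1

**Proposition 8.** Every $s$-admissible set $V\subseteq[H]^C$ has a nested colouring.

*Proof.* Call two distinct blocks of depth $j$ *siblings* if they lie in the same block of depth $j-1$. Any two distinct words $x,y$ are separated by exactly one pair of siblings, namely their blocks of depth $\delta(x,y)$. So it suffices to colour the edges between siblings.

For each unordered pair of siblings, of depth $j$ say, name one $X$ and the other $Y$. Let $P$ be the common $j$th level set of the words in $X$, and $Q$ that of the words in $Y$. By admissibility, we can fix distinct colours

$$a_1,\dots,a_s\in Q\setminus P,\qquad b_1,\dots,b_s\in P\setminus Q.$$

All words in $X\cup Y$ agree below level $j$. Hence, for all $x\in X$, $y\in Y$ and $d\in[s]$,

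$$y_{a_d}=j<x_{a_d},\qquad x_{b_d}=j<y_{b_d}.$$

That is,

$$y\prec_{a_d}x,\qquad x\prec_{b_d}y. \tag{5}$$

Put $\xi(x)=(x_{a_1},\dots,x_{a_s})$ and $\eta(y)=(y_{b_1},\dots,y_{b_s})$. Give $xy$ the colour

$$\begin{cases}a_d&\text{if }\gamma(\xi(x),\eta(y))=(\mathsf A,d),\\ b_d&\text{if }\gamma(\xi(x),\eta(y))=(\mathsf B,d).\end{cases}$$

Condition (N1) follows from (5).

For (N2), suppose that $w\prec_c v\prec_c v'$ and that $wv$ and $wv'$ both have colour $c$. Let $j=w_c=\delta(w,v)$. The words $v$ and $v'$ agree at all levels below $v_c$, and $v_c>j$. So they lie in the same block of depth $j$, and both edges were coloured using the same pair of siblings $X,Y$.

* If $w\in Y$, then $c\in Q$, so $c=a_d$ for some $d$. Property (A) gives $v_c=v'_c$, contradicting $v\prec_c v'$.
* If $w\in X$, then $c\in P$, so $c=b_d$ for some $d$. Restricting $v\prec_c v'$ to the coordinates $b_1,\dots,b_s$ gives $\eta(v)\prec_d\eta(v')$, contradicting (B). ∎

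*Proof of Theorem 1.* Let $L$ be the largest integer with $512\cdot4^LL^3\le k$. Since $k\ge10^{19}$, we have $L\ge20$. Put $t=\lfloor k/H\rfloor$, so that $t\ge512HL^3=sL$.

Apply Lemma 6 with $i=H$, followed by Proposition 8 and Lemma 5. We obtain a colouring of $K_N$ with $Ht\le k$ colours and no monochromatic triangle, where

$$N\ge\left(\frac{H!}{8^H}\right)^t\ge\left(\frac H{8e}\right)^{Ht}\ge\left(\frac H{8e}\right)^kH^{-H}\ge\left(\frac H{16e}\right)^k.$$

The last two inequalities use $Ht>k-H$ and $H^H=2^{HL}\le2^k$.

Since $4^{L+1}\le k$, we have $L+1\le\frac12\log k$. The maximality of $L$ now gives

$$k<2048H^2(L+1)^3\le256H^2\log^3k.$$

Thus $H>\sqrt k/(16\log^{3/2}k)$. Since $256e<700$ and $R_k(K_3)>N$, the theorem follows. ∎

## 5. Proof of Theorem 3

Consider a nested $k$-colouring on a set $V$ of words, and fix $D>4\sqrt k$. For nonempty $S\subseteq V$, let $\kappa(S)$ be the number of colours used inside $S$. Choose $S$ to maximise $|S|D^{-\kappa(S)}$.

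If $|S|=1$, then $|V|\le D^k$. So it suffices to rule out $n:=|S|\ge2$, and then let $D$ decrease to $4\sqrt k$.

By the choice of $S$, for each colour $c$ used in $S$,

$$\text{every subset of $S$ with no edge of colour $c$ has size at most }n/D. \tag{6}$$

From now on, blocks are taken within $S$. Let $j\ge0$ be the greatest depth at which some block has more than $n/2$ elements. Fix a word $z$ in that block, and let $B_0\supseteq\dots\supseteq B_j$ be its blocks of depths $0,\dots,j$. Call a pair $xy$ *central* if both words agree with $z$ at every level below $\delta(x,y)$.

**There are at least $n^2/4$ central pairs.** Given $x\in S$, let $i\le j$ be greatest with $x\in B_i$, and let $B$ be the block of depth $i+1$ containing $x$. Then $|B|\le n/2$. Indeed, if $i=j$ this follows from the choice of $j$, and if $i<j$ then $B$ is disjoint from $B_j$. Every $y\notin B$ has $\delta(x,y)\le i+1$, so $xy$ is central. Thus each word lies in at least $n/2$ central pairs.

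**Each colour is used on at most $4n^2/D^2$ central pairs.** For a colour $c$ used in $S$, define

$$T_c=\{x\in S: x\text{ agrees with $z$ at every level below }x_c\}.$$

By (N1), every central pair of colour $c$ has an endpoint in $T_c$. By Lemma 5 and (6), each word has at most $n/D$ neighbours of colour $c$ in $S$. It remains to show that $|T_c|\le4n/D$.

Any $y,y'\in T_c$ with $y_c<y'_c$ satisfy $y\prec_c y'$. Fix $x\in T_c$ and consider its colour-$c$ neighbours $y\in T_c$ with $y_c>x_c$. By (N2), they all have the same value $y_c$. Call this value $\phi(x)$, and put $\phi(x)=x_c+1$ if there are no such neighbours.

Form a random set $Z$ by including each positive integer independently with probability $1/2$. The set

$$\{x\in T_c:x_c\in Z,\ \phi(x)\notin Z\}$$

contains no edge of colour $c$, and its expected size is $|T_c|/4$. By (6), $|T_c|\le4n/D$.

Combining the two counts gives $n^2/4\le4kn^2/D^2$, contradicting $D>4\sqrt k$. ∎

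## 6. Proof of Corollary 4

Both deductions follow Steiner [11], with Theorem 1 as the new input.

**(a)** Let $a_p(n)$ be the least number of colours needed to colour $K_n$ with no monochromatic member of $\mathcal O_p$. For an integer $h$, put

$$q=\lceil2h\ln h\rceil,\qquad \sigma=q(q+1)+1,\qquad \tau=\sigma\lceil\ln h\rceil,$$

$$N_h=\left\lceil (h!)^{\tau-\sigma}\,\sigma^{-h}\,\big(e\lceil\ln h\rceil\big)^{-2\sigma h}\right\rceil.$$

Steiner's recursion [11, Lemma 3.3] states that, for fixed $p$ and sufficiently large $h$,

$$a_{p+1}(N_h)\le h\tau\,a_p(h+1). \tag{7}$$

Note that $\ln N_h\sim h\tau\ln h\sim4h^3\ln^4h$. We prove by induction on $p\ge1$ that

$$a_p(n)\le(2+o(1))\frac{\ln n}{\ln^{(p+1)}n}. \tag{8}$$

The case $p=1$ follows from Theorem 1. For the inductive step, take the least $h$ with $N_h\ge n$. Then $\ln N_h\sim\ln n$. Since $p\ge1$, we also have $\ln^{(p+1)}h\sim\ln^{(p+2)}n$. Hence (7) gives

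$$a_{p+1}(n)\le(2+o(1))\frac{h\tau\ln h}{\ln^{(p+1)}h}=(2+o(1))\frac{\ln n}{\ln^{(p+2)}n}.$$

Finally, fix $0<\varepsilon<1/2$ and put $n=\lfloor(\ln^{(p-1)}k)^{(1/2-\varepsilon)k}\rfloor$. Then $\ln^{(p+1)}n\sim\ln^{(p)}k$, so (8) gives $a_p(n)\le k$ for all large $k$.

**(b)** By Theorem 1, there is $k=O(r^2\log^3r)$ such that $K_n$, with $n=r^k+1$, has a $k$-colouring with no monochromatic triangle. Note that $n=\exp(O(r^2\log^4r))$.

A graph of chromatic number at least $n$ has a subgraph $G$ of chromatic number exactly $n$. Pull back the edge colouring of $K_n$ along a proper vertex colouring $G\to K_n$. This partitions the edges of $G$ into $k$ triangle-free graphs. The product of their chromatic numbers is at least $\chi(G)>r^k$, so one of them has chromatic number greater than $r$. ∎
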